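\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\CC}{\mathcal C}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jx}[1]{\langle #1\rangle}

\begin{document}

\title[Symmetry of Partially Localized Solutions]{Symmetry of Partially Localized Solutions of the Nonlinear Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a bounded positive solution of $\Delta u-u+u^p=0$ in $\R^k\times\R^\ell$ which decays uniformly in the last $\ell$ variables is radially symmetric in them when $k\le 2$. No condition is imposed on its behavior in the first $k$ variables. We also show that the statement fails for every $k\geq 10$. For $\ell=1$, it holds for all $k$ if the solution is bounded away from zero on $\R^k\times\{0\}$. The symmetry results hold for general nonlinearities.
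\end{abstract}

\maketitle

\section{Introduction}

This paper studies whether a positive solution of
\begin{equation}\label{eq}
\Delta u+f(u)=0 \quad\text{in } \R^N=\R^k\times\R^\ell
\end{equation}
which decays in the variables $y\in\R^\ell$ must be radially symmetric in $y$. The model case is the stationary nonlinear Schr\"odinger equation, where $f(u)=u^p-u$ with $p>1$. Throughout the paper, we assume
$$f\in C^{1,\sigma}_{loc}([0,\infty)) \text{ for some } \sigma\in(0,1),\qquad f(0)=0,\qquad f'(0)=-1.$$
A bounded positive solution is called \emph{partially localized} if $u(x,y)\to0$ as $|y|\to\infty$, uniformly in $x\in\R^k$.

For $k=0$, radial symmetry is the classical theorem of Gidas, Ni and Nirenberg \cite{GNN}. In \cite{Da}, Dancer found partially localized solutions which are periodic and nonconstant in $x$, so the problem does not reduce to this case. Solutions with $k=1$ were then studied by Busca and Felmer \cite{BF}, and by Gui, Malchiodi and Xu \cite{GMX}, who proved axial symmetry for a range of exponents. In \cite{FMR}, Farina, Malchiodi and Rizzi considered general $k$, and obtained symmetry under additional conditions such as periodicity in $x$ or decay of certain derivatives. To our knowledge, the question without such conditions was open for every $k\ge2$, even in $\R^3$.

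The difficulty is that a moving plane may stop because of a contact at $x=\infty$. In that case, one learns only that some limit of translates of $u$ is symmetric. We show that the answer depends on $k$.

\medskip
\noindent\textbf{Theorem 3.4.} If $k\le2$, then every partially localized solution of \eqref{eq} has the form $u(x,y)=v(x,|y-y_0|)$ for some $y_0\in\R^\ell$, where $v$ is strictly decreasing in its last variable.
\medskip

This settles the question in $\R^3$. There, for $\ell=1$, decay on one side is enough.

\medskip
\noindent\textbf{Theorem 3.5.} Let $u$ be a bounded positive solution of \eqref{eq} in $\R^2\times \R$ with $u(x,z)\to0$ as $z\to+\infty$, uniformly in $x$. Then either $u_z<0$ everywhere, or $u$ is even about a plane $\{z=\lambda\}$ and $u_z<0$ above it. For $f(u)=u^p-u$, only the second case occurs.
\medskip

For larger $k$, a lower bound on $u$ gives symmetry.

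\medskip
\noindent\textbf{Theorem 4.4.} Let $k$ be arbitrary, and let $u$ be a partially localized solution in $\R^k\times\R$ with $\inf_x u(x,0)>0$. Then $u$ is even about a hyperplane $\{z=\lambda\}$ and $u_z<0$ above it.
\medskip

Without any additional condition, the answer in high dimensions is negative.

\medskip
\noindent\textbf{Theorem 5.2.} Let $k\ge10$, $\ell\ge1$ and $1<p<\frac{\ell+7}{\ell+3}$. Then $\Delta u-u+u^p=0$ has a partially localized solution in $\R^k\times\R^\ell$ which is not radially symmetric in $y$ about any point.
\medskip

To prove symmetry, we cut the nested sets $\{u>t\}$ by parallel lines, and show that the midpoints of the resulting intervals satisfy a Caccioppoli inequality. This is a localized, infinitesimal form of Brock's continuous Steiner symmetrization \cite{Br}. The midpoint is also related to the Alexandrov function of Korevaar, Kusner and Solomon \cite{KKS}. We then use a logarithmic cutoff, as in \cite{BCN}, when $k\le2$, and Moser's method \cite{Mo} for Theorem 4.4.

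Section 2 contains the definitions and the standard facts we need. We prove the Caccioppoli inequality and treat $k\le 2$ in Section 3. Section 4 deals with solutions bounded away from zero, and Section 5 gives the counterexample. Section 6 describes what remains open.

\section{Preliminaries}

By a \emph{solution}, we always mean a bounded positive classical solution of \eqref{eq}. By Schauder estimates, the translates of a solution are precompact in $C^2_{loc}$. Since $f(u)/u$ is bounded, Harnack's inequality and the interior gradient estimate give
\begin{equation}\label{harnack}
|\nabla u|\le Cu .
\end{equation}

\noindent\textbf{Notation:} We fix $\delta_0>0$ with $f'\le-\frac12$ on $[0,\delta_0]$. We write $A\asymp B$ if $C^{-1}B\le A\le CB$, and $\jx{x}=(1+|x|^2)^{1/2}$. When one direction is distinguished, points of $\R^N$ are written $(\xi,z)\in\R^{N-1}\times\R$.
\medskip

The first lemma follows by comparison with $\epsilon\sum_i\cosh(X_i/2)$, where $X\in\R^N$.

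\begin{lem}[Maximum Principle]
Let $\Omega\subset\R^N$ be open, and let $w\in C(\overline\Omega)\cap W^{2,N}_{loc}(\Omega)$ be bounded above. If $\Delta w\ge\frac12w$ on $\{w>0\}$ and $w\le0$ on $\partial\Omega$, then $w\le0$.
\end{lem}

The next facts apply to derivatives of solutions and to differences of solutions.

\begin{lem}[\cite{GT}, \cite{Ar}]
Let $\Delta w+cw=0$ in $\R^N$ with $c$ bounded. If $w$ vanishes on a nonempty open set, then $w\equiv0$. If $w\ge0$ in an open half-space and $w\not\equiv0$, then $w>0$ there, and its inner normal derivative is positive at every boundary point where $w=0$.
\end{lem}

We say that $u$ \emph{decays upwards} if $u(\xi,z)\to0$ as $z\to+\infty$, uniformly in $\xi$.

\begin{lem}
If a solution $u$ decays upwards, then there is $\Lambda$ such that
\begin{equation}\label{reflect}
u(\xi,z)\le u(\xi,2\lambda-z)\quad\text{whenever } z>\lambda\ge\Lambda .
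\end{equation}
Hence $u_z\le0$ for $z\ge\Lambda$, and $\sup_\xi\int_\lambda^\infty(|u_z|+u_z^2)\,dz<\infty$ for every $\lambda\in\R$. If $u$ is partially localized, then $u+|\nabla u|\le Ce^{-|y|/2}$.
\end{lem}

\begin{proof}
Choose $\Lambda$ with $u\le\delta_0$ for $z\ge\Lambda$, and apply Lemma 2.1 to $u(\xi,z)-u(\xi,2\lambda-z)$ in $\{z>\lambda\}$. The integral bound follows because $u$ and $u_z$ are bounded and $u$ is monotone for $z\ge\Lambda$. For the last statement, apply Lemma 2.1 to $u-Ce^{-|y|/2}$ in $\{|y|>\rho\}$ with $\rho$ large, and use \eqref{harnack}.
\end{proof}

Now we introduce the main object of the paper.

\begin{defn}
A \emph{chord} of $u$ over $(\xi,t)$, where $t>0$, is a bounded component $(a,b)$ of $\{z: u(\xi,z)>t\}$. We call $t$ its \emph{level}, and set
$$m=\frac{a+b}2,\quad \alpha=u_z(\xi,a),\quad \beta=-u_z(\xi,b),\quad P=\nabla_\xi u(\xi,a),\quad Q=\nabla_\xi u(\xi,b).$$
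The chord is \emph{regular} if $\alpha>0$ and $\beta>0$.
\end{defn}

By the implicit function theorem, the regular chords form a manifold $\CC$ with local coordinates $(\xi,t)$. Derivatives and integrals on $\CC$ refer to these coordinates. Let $\CC_\xi$ be the set of regular chords over $\xi$. By Sard's theorem in one variable, for each $\xi$ and almost every $t$, all chords over $(\xi,t)$ are regular. A chord is determined by its upper endpoint, and $|dt|=\beta\,|db|$. Therefore
\begin{equation}\label{mass}
\int_{\CC_\xi\cap\{m>\lambda\}}dt\le\int_\lambda^\infty|u_z|\,dz,\qquad
\int_{\CC_\xi\cap\{m>\lambda\}}\beta\,dt\le\int_\lambda^\infty u_z^2\,dz .
\end{equation}

Note also that \eqref{reflect} implies $m\le\Lambda$ on $\CC$. Otherwise, choose $\lambda$ with $\max(\Lambda,a)<\lambda<m$. Then $z=2\lambda-a$ lies in $(\lambda,b)$, so $u(\xi,z)>t=u(\xi,2\lambda-z)$.

On $\CC$, define
\begin{align*}
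F&=\Big(Q-P,\ \tfrac12|\nabla u(\xi,b)|^2-\tfrac12|\nabla u(\xi,a)|^2\Big),\\
D&=\frac14\Big(\frac1\alpha+\frac1\beta\Big)\Big(|Q-P|^2+(\alpha-\beta)^2\Big).
\end{align*}

\begin{lem}
For any $C^2$ function $u$, we have on $\CC$
$$\dv F=\Delta u(\xi,b)-\Delta u(\xi,a),\qquad F\cdot\nabla m=D .$$
In particular, $\dv F=0$ if $u$ is a solution. Moreover,
\begin{equation}\label{Dbounds}
|Q-P|^2\le4\beta D,\qquad \alpha\beta(\alpha+\beta)\,m_t^2\le D .
\end{equation}
\end{lem}

\begin{proof}
Along either endpoint, differentiation in $\xi_i$ acts as $\partial_i-(u_i/u_z)\partial_z$, and differentiation in $t$ acts as $u_z^{-1}\partial_z$. So the divergence of $(\nabla_\xi u,\frac12|\nabla u|^2)$ in the coordinates $(\xi,t)$ equals $\Delta u$. For a solution, this is $-f(t)$ at both endpoints. Next,
\begin{equation}\label{gradm}
2\nabla m=\Big(\frac Q\beta-\frac P\alpha,\ \frac1\alpha-\frac1\beta\Big).
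\end{equation}
Taking the product with $F$ gives
$$2F\cdot\nabla m=\frac{|Q-P|^2}{2\alpha}+\frac{|Q-P|^2}{2\beta}+\frac{(\beta^2-\alpha^2)(\beta-\alpha)}{2\alpha\beta}=2D .$$
The inequalities \eqref{Dbounds} follow from the definition of $D$ and \eqref{gradm}.
\end{proof}

The counterexample will be built from the ground state.

\begin{lem}[\cite{BL}, \cite{We}, \cite{Kw}]
Let $d\ge3$ and $1<p<\frac{d+2}{d-2}$. Then $\Delta U-U+U^p=0$ has a positive, radial, strictly decreasing solution on $\R^d$ with $U(Y)\le Ce^{-|Y|}$. The operator $A=-\Delta+1-pU^{p-1}$ on $L^2(\R^d)$ has exactly one negative eigenvalue $-\mu$, which is simple. Its kernel is spanned by the derivatives $\partial_iU$. On the orthogonal complement of these eigenfunctions, $A\ge c>0$.
\end{lem}

\section{Symmetry for Two Nondecaying Variables}

In this section, $u$ is a solution which decays upwards. By Lemma 2.4, the midpoint $m$ satisfies an elliptic equation in divergence form on $\CC$. However, chords split as the level rises, and $m$ jumps when they do. We first show that these jumps have a favorable sign.

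\begin{lem}
Let $h:\R\to[0,\infty)$ be continuous, nondecreasing and piecewise $C^1$, with $h=0$ on some interval $(-\infty,\lambda]$. Let $\chi$ be a compactly supported Lipschitz function on $\R^{N-1}$. Then, with the convention $h'=0$ at the corners of $h$,
$$\int_\CC\chi^2h'(m)D\le2\int_\CC|\chi|\,|\nabla\chi|\,h(m)\,|Q-P|<\infty .$$
\end{lem}

\begin{proof}
The right side is finite by \eqref{mass}, Lemma 2.3 and the bound $m\le\Lambda$. By approximation and Fatou's lemma, we may assume that $h$ and $\chi$ are $C^1$.

\medskip
\noindent\textbf{Step 1:} An inequality for polynomials.
\medskip

Let $B\subset\R^{N-1}$ be an open ball, $I$ a compact interval, and $\tau>0$. Let $v$ be a polynomial with $v<\tau$ on $\overline B\times\partial I$. In this step, we use the chords of $v$ contained in $I$, over $(\xi,t)\in B\times(\tau,\infty)$. We claim that for $0\le\zeta\in C^1_c(B\times(\tau,\infty))$,
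\begin{equation}\label{poly}
\int_\CC\Big[\zeta h'(m)D+h(m)F\cdot\nabla\zeta+\zeta h(m)\big(\Delta v(\xi,b)-\Delta v(\xi,a)\big)\Big]\le0 .
\end{equation}

Let $K$ be the set of $(\xi,t)\in B\times(\tau,\infty)$ such that $t$ is a critical value of $v(\xi,\cdot)$ on $I$. It is relatively closed, semialgebraic, and finite over each $\xi$. Outside $K$, define
$$G(\xi,t)=\sum h(m)F,$$
where the sum is over all chords over $(\xi,t)$. The number of terms is bounded. The endpoints of the chords are bounded semialgebraic functions. On lines parallel to the axes they have a uniformly bounded number of monotone pieces, so their gradients are integrable. Thus $G$ is bounded, and it is $C^1$ with integrable gradient outside $K$. Since $K$ has finite $(N-1)$-dimensional measure, $G$ has bounded variation, and its derivative consists of an absolutely continuous part and a jump part along $K$ \cite[Proposition 4.4]{AFP}. By Lemma 2.4, \eqref{poly} follows once we show that the jump part of $\dv G$ is nonnegative.

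By cell decomposition \cite{BCR}, we may discard a set of $\xi$ of dimension at most $N-2$ so that the following holds locally. The critical points of $v(\xi,\cdot)$ with value above $\tau$ are finitely many analytic functions of $\xi$, and any two of their critical values are either identical or everywhere distinct. The discarded part of $K$ has dimension at most $N-2$, and does not contribute to the jump.

Consider one sheet $t=t_*(\xi)$ of $K$, with upward normal $n=(-\nabla t_*,1)$. Fix $\xi$ and put
$$E(z)=\tfrac12\big|\nabla v(\xi,z)-(\nabla t_*(\xi),0)\big|^2\ge0 .$$
For every chord $(a,b)$, we have $F\cdot n=E(b)-E(a)$. If $z_*(\xi)$ is a critical point with value $t_*(\xi)$, differentiating $v(\xi,z_*(\xi))=t_*(\xi)$ gives $E(z_*)=0$.

As $t\uparrow t_*$, the chords converge to the components $[a,b]$ of $\{v(\xi,\cdot)\ge t_*\}$. A component with $a=b$ contributes nothing from either side. A component with $a<b$ is divided by the zeros of $v-t_*$ into intervals with midpoints $m_1<\dots<m_r$. These intervals are the limits of the chords as $t\downarrow t_*$. The interior division points are critical points, so $E$ vanishes at them. Hence the contribution of $[a,b]$ to $(G^+-G^-)\cdot n$ is
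$$\big(h(m_r)-h(m)\big)E(b)+\big(h(m)-h(m_1)\big)E(a),\qquad m=\frac{a+b}2 .$$
This is nonnegative because $m_1\le m\le m_r$. So \eqref{poly} holds.

\medskip
\noindent\textbf{Step 2:} The inequality for $u$.
\medskip

Let $\zeta$ be as above. Choose $z_+>\lambda$ with $u<\tau$ for $z\ge z_+$, and let $I=[2\lambda-z_+-1,z_+]$. Let $v=\psi(z)u$, where $\psi$ is a smooth cutoff which equals $1$ for $z\ge2\lambda-z_+$ and vanishes at the left end of $I$. A chord with level above $\tau$ and $m>\lambda$ has $a>2\lambda-z_+$. So $u$ and $v$ have the same chords of this kind, and no other chord contributes to \eqref{poly}.

Take polynomials $v_j\to v$ in $C^2(\overline B\times I)$. Parametrize chords by their upper endpoints, so that \eqref{poly} for $v_j$ becomes an integral over $B\times I$ with weight $\max(-\partial_zv_j,0)$. For almost every $(\xi,z)$ with $v_z<0$, the number $v(\xi,z)$ is a regular value of $v(\xi,\cdot)$. If it exceeds $\tau$, then $(\xi,z)$ is the upper endpoint of a regular chord of $v$, and the chords of $v_j$ with this upper endpoint converge to it. Where $v_z\geq0$, the weights tend to zero. Where $v\le\tau$, the integrand vanishes for large $j$.

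We apply Fatou's lemma to the first term of \eqref{poly} and bounded convergence to the other two. The third term vanishes in the limit, since $u$ is a solution. We obtain, for the chords of $u$,
$$\int_\CC\zeta h'(m)D\le-\int_\CC h(m)F\cdot\nabla\zeta .$$

Finally, take $\zeta=\chi(\xi)^2\eta(t)$, where $0\le\eta\le1$, $\eta=0$ for $t\le\epsilon$, $\eta=1$ on $[2\epsilon,\sup u]$, and $|\eta'|\le2/\epsilon$. By \eqref{harnack}, the last component of $F$ is $O(t^2)$. So by \eqref{mass}, the term containing $\eta'$ is $O(\epsilon)$. Letting $\epsilon\to0$ proves the lemma.
\end{proof}

Call $\Phi:\R\to[0,\infty)$ \emph{admissible} if it is convex, vanishes on some interval $(-\infty,\lambda]$, and is $C^1$ on $[\lambda,\infty)$. For such $\Phi$, let $h_\Phi(s)=\int_{-\infty}^s(\Phi')^2$. By convexity, $h_\Phi\le\Phi\Phi'$.

\begin{lem}
Let $\Phi$ be admissible, and let $\Psi\geq 0$ be continuous with $h_\Phi\le\Psi\Phi'$ on the range of $m$. For example, one can take $\Psi=\Phi$. Then
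$$\int_\CC\chi^2\,\Phi'(m)^2D\le16\int_\CC|\nabla\chi|^2\,\Psi(m)^2\beta$$
for every compactly supported Lipschitz $\chi$, and for $\chi=e^{-\theta|\xi|}$ with $\theta>0$.
\end{lem}

\begin{proof}
By \eqref{mass} and Lemma 2.3, Lemma 3.1 extends to the exponential weights by truncation. Apply it with $h=h_\Phi$. By \eqref{Dbounds}, its right side is at most $4\int_\CC|\chi||\nabla\chi|\Psi\Phi'\sqrt{\beta D}$. Its left side is finite, so the Cauchy--Schwarz inequality gives the result.
\end{proof}

\begin{lem}
Suppose that $D\equiv0$ on $\CC$. Then either $u_z<0$ everywhere, or $u$ is even about a hyperplane $\{z=\lambda_0\}$ and $u_z<0$ above it.
\end{lem}

\begin{proof}
If $u_z\le0$ everywhere, the first case holds by Lemma 2.2. Assume that $u_z>0$ somewhere. By Sard's theorem and the decay of $u$, the lower endpoints of regular chords are dense in $\{u_z>0\}$. In particular, $\CC\ne\emptyset$.

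Since $D=0$, we have $P=Q$ and $\alpha=\beta$. So $m$ is locally constant by \eqref{gradm}. If $\lambda_0$ is one of its values, then $u(\xi,z)=u(\xi,2\lambda_0-z)$ on an open set, and hence everywhere by Lemma 2.2. A second value of $m$ would make $u$ periodic in $z$, contradicting the decay. So $m\equiv\lambda_0$, and $\{u_z>0\}\subset\{z\le\lambda_0\}$. Lemma 2.2 now gives $u_z<0$ for $z>\lambda_0$.
\end{proof}

We can now prove the first two theorems.

\begin{thm}
If $k\le2$, then every partially localized solution of \eqref{eq} has the form $u(x,y)=v(x,|y-y_0|)$ for some $y_0\in\R^\ell$, where $v$ is strictly decreasing in its last variable.
\end{thm}

\begin{proof}
By adding variables, we may assume $k=2$. Fix a unit vector $e\in\R^\ell$, and write $y=(y',z)$ with $z=y\cdot e$, so that $\xi=(x,y')$. For any $\lambda$, apply Lemma 3.2 with $\Phi(s)=\Psi(s)=(s-\lambda)_+$. Since $m\le\Lambda$, \eqref{mass} gives
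\begin{equation}\label{cacc}
\int_{\CC\cap\{m>\lambda\}}\chi^2D\le C_\lambda\int_{\{z>\lambda\}}|\nabla\chi|^2u_z^2\,d\xi\,dz .
\end{equation}
Take $\chi=\chi_R(x)\omega(y'/\rho)$. Here $\omega$ is a cutoff equal to $1$ near the origin, and $\chi_R$ equals $1$ for $|x|\le R$, equals $2-\log|x|/\log R$ for $R\le|x|\le R^2$, and vanishes for $|x|\ge R^2$. Let $\rho\to\infty$. By the exponential decay in Lemma 2.3,
$$\int_{\CC\cap\{m>\lambda\}}\chi_R^2D\le C_\lambda\int_{\R^2}|\nabla\chi_R|^2\,dx=\frac{2\pi C_\lambda}{\log R}.$$
Letting $R\to\infty$, and then $\lambda\to-\infty$, we get $D\equiv0$.

The first case of Lemma 3.3 is impossible, because $u$ also decays as $z\to-\infty$. So for every $e$, the function $u$ is even about a hyperplane $\{y\cdot e=\lambda(e)\}$, and strictly decreasing away from it. If $y_0$ is a maximum point of $u(0,\cdot)$, then $\lambda(e)=y_0\cdot e$ for all $e$. The theorem follows.
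\end{proof}

\begin{thm}
Let $u$ be a bounded positive solution of \eqref{eq} in $\R^2\times \R$ with $u(x,z)\to0$ as $z\to+\infty$, uniformly in $x$. Then either $u_z<0$ everywhere, or $u$ is even about a plane $\{z=\lambda\}$ and $u_z<0$ above it. For $f(u)=u^p-u$, only the second case occurs.
\end{thm}

\begin{proof}
Here $\xi=x\in\R^2$, and \eqref{cacc} holds as before. By Lemma 2.3, $\int_\lambda^\infty u_z^2\,dz$ is bounded independently of $x$. Taking $\chi=\chi_R$ gives $D\equiv0$, and Lemma 3.3 applies.

Suppose that $f(u)=u^p-u$ and $u_z<0$ everywhere. Then the linearized equation has the positive solution $-u_z$, so $\int|\nabla\phi|^2\ge\int f'(u)\phi^2$ for all $\phi\in H^1(\R^3)$. Let $\phi=u\eta$ with $\eta(X)=e^{-\epsilon|X|}$. Multiplying the equation by $u\eta^2$ gives
$$\int|\nabla\phi|^2+\int\phi^2=\int u^{p-1}\phi^2+\epsilon^2\int\phi^2 .$$
These two relations imply
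$$(1-\epsilon^2)\int\phi^2\le\int u^{p-1}\phi^2\le\frac{\epsilon^2}{p-1}\int\phi^2,$$
which is false for small $\epsilon$.
\end{proof}

\section{Symmetry for Solutions Bounded Away from Zero}

In this section, $k$ is arbitrary, $\ell=1$, and $u(x,z)$ is a partially localized solution with $\inf_xu(x,0)>0$. Every limit of translates of $u$ in $x$ is a solution with the same properties. We use the lower bound to turn Lemma 3.2 into a uniformly elliptic estimate. We begin with the tails of $u$.

\begin{lem}
There is $L>0$ such that $-\operatorname{sign}(z)\,u_z\asymp u$ for $|z|\ge L$.
\end{lem}

\begin{proof}
It is enough to consider $z>0$. By Lemma 2.3, both $g=u$ and $g=-u_z$ solve equations of the form $\Delta g=(1+\varepsilon)g$ with $|\varepsilon|\le Ce^{-\sigma z/2}$. Let $\psi_\pm=e^{-z}\pm e^{-(1+\sigma/4)z}$. If $L>\Lambda$ is large, then on $\{z\ge L\}$ we have $|\varepsilon|\le\frac12$, $\psi_+$ is a subsolution, and $\psi_-$ is a positive supersolution.

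By \eqref{harnack}, $\inf_xu(x,L)>0$. Also $\inf_x(-u_z(x,L))>0$, since otherwise Lemma 2.2 would give a limit of translates of $u$ which is independent of $z$. By Lemma 2.1, both functions $g$ satisfy $c\psi_+\le g\le C\psi_-$ for $z\ge L$.
\end{proof}

Fix $t_0\in(0,\delta_0]$ such that $u\ge4t_0$ on $\{|z|\le L\}$. For $t\le2t_0$, there is exactly one chord over $(x,t)$, and it has $\alpha\asymp\beta\asymp t$. So we can regard
$$S=\R^k\times[t_0,2t_0]$$
as a subset of $\CC$. By \eqref{gradm},
\begin{equation}\label{ell}
|\nabla m|^2\le CD\quad\text{on } S .
\end{equation}
Let $\lambda^+$ and $\lambda^-$ be the supremum and the infimum of $m$ over the regular chords of level at least $t_0$. Both are finite. Put $T(x)=\max_zu(x,z)\geq 4t_0$.

\begin{lem}
The following statements hold.
\begin{enumerate}
\item[(i)] Inequality \eqref{reflect} holds with $\Lambda=\lambda^+$. In particular, $m\le\lambda^+$ on $\CC$.
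\item[(ii)] $\sup_Sm=\lambda^+$.
\item[(iii)] There is $\epsilon_0>0$ with the following property. Suppose that some regular chord over $x$ has level at least $t_0$ and $m>\lambda^+-\epsilon_0$. Then for each $t\in(0,T(x))$ there is exactly one chord over $(x,t)$, and $\alpha\asymp\beta\asymp t\sqrt{T(x)-t}$, with constants independent of $x$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z>\lambda\ge\lambda^+$, and suppose that $u(x,z)>\max(t_0,u(x,2\lambda-z))$. Choose a regular value $t$ of $u(x,\cdot)$ strictly between these two numbers. The chord over $(x,t)$ which contains $z$ has $m>\lambda$, contradicting the definition of $\lambda^+$. So $u(x,z)\le\delta_0$ wherever $u(x,z)>u(x,2\lambda-z)$ and $z>\lambda$. Lemma 2.1 gives (i).

Now take regular chords $(a_j,b_j)$ over $(x_j,t_j)$ with $t_j\ge t_0$ and midpoints tending to $\lambda^+$. After passing to a subsequence, $a_j\to a$, $b_j\to b$, and $u(x_j+\cdot\,,\cdot)\to\hat u$ in $C^2_{loc}$. By (i), the function
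$$w(x,z)=\hat u(x,2\lambda^+-z)-\hat u(x,z)$$
is nonnegative for $z>\lambda^+$. If $a<b$, then $w(0,b)=0$. If $a=b=\lambda^+$, then $\hat u_z(0,\lambda^+)=0$ by Rolle's theorem, so $w_z(0,\lambda^+)=0$. In both cases, $w\equiv0$ by Lemma 2.2. Applying the same lemma to $-\hat u_z$, we get $\hat u_z<0$ for $z>\lambda^+$, and $\hat u_{zz}<0$ on $\{z=\lambda^+\}$.

It follows that $m(x_j,t_0)\to\lambda^+$, which proves (ii). It also follows that, for large $j$, the function $u(x_j,\cdot)$ has exactly one critical point $z_j$. On the set where $u(x_j,\cdot)\ge t_0$, we have
$$|u_z|\asymp|z-z_j|,\qquad T(x_j)-u\asymp|z-z_j|^2,$$
with constants independent of $j$. Together with Lemma 4.1, this gives the conclusion of (iii) along the subsequence. If (iii) were false, we could choose the original sequence so that the conclusion fails at $x_j$ with comparison constant $j$. This is a contradiction.
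\end{proof}

\begin{lem}
There are $\theta_0>0$ and $C$ such that
$$\int_Se^{-2\theta|x|}\,|\nabla(\Phi(m))|^2\le C\theta^2\int_Se^{-2\theta|x|}\,\Phi(m)^2$$
for all $0<\theta\le\theta_0$ and all admissible $\Phi$ which vanish on $(-\infty,\lambda^+-\epsilon_0]$.
\end{lem}

\begin{proof}
Let $V=\Phi(m)$, which is bounded. We claim that for every $x$,
\begin{equation}\label{hardy}
\int_{\CC_x}V^2\beta\,dt\le C\int_{t_0}^{2t_0}V^2\,dt+C\int_{\CC_x}\Phi'(m)^2D\,dt .
\end{equation}
Suppose first that $x$ is as in Lemma 4.2(iii), and write $T=T(x)$. Integration by parts and the Cauchy--Schwarz inequality give
\begin{align*}
\int_0^{t_0}V^2\,t\,dt&\le CV(t_0)^2+C\int_0^{t_0}V_t^2\,t^3\,dt,\\
\int_{2t_0}^TV^2(T-t)^{1/2}\,dt&\le CV(2t_0)^2+C\int_{2t_0}^TV_t^2(T-t)^{5/2}\,dt .
\end{align*}
Also, $V(t_0)^2+V(2t_0)^2\le C\int_{t_0}^{2t_0}(V^2+V_t^2)\,dt$. By \eqref{Dbounds}, we have $t^3(T-t)^{3/2}V_t^2\le C\Phi'(m)^2D$. This proves \eqref{hardy} for such $x$. For any other $x$, the function $V$ vanishes on all regular chords of level at least $t_0$, and the inequality on $(0,t_0)$ suffices.

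Let $\chi=e^{-\theta|x|}$. By Lemma 3.2 and \eqref{hardy},
$$\int_\CC\chi^2\Phi'(m)^2D\le C\theta^2\int_S\chi^2V^2+C\theta^2\int_\CC\chi^2\Phi'(m)^2D .$$
The left side is finite, so the last term can be absorbed when $\theta$ is small. We conclude by \eqref{ell}.
\end{proof}

\begin{thm}
Let $k$ be arbitrary, and let $u$ be a partially localized solution in $\R^k\times\R$ with $\inf_x u(x,0)>0$. Then $u$ is even about a hyperplane $\{z=\lambda\}$ and $u_z<0$ above it.
\end{thm}

\begin{proof}
For $R\ge1$, let $\nu_R$ be the probability measure on $S$ proportional to $e^{-2|x|/R}dx\,dt$.

\medskip
\noindent\textbf{Step 1:} For each $\epsilon\in(0,\epsilon_0]$, we have $\nu_R\{m>\lambda^+-\epsilon\}\ge\frac23$ for all large $R$.
\medskip

Suppose that this fails along a sequence $R\to\infty$. For $0<\delta<\epsilon/2$, let
$$\Phi(s)=\max\Big(\log\frac{\epsilon}{\lambda^+-s+\delta},\,0\Big)\qquad\text{for } s\le\lambda^+,$$
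and extend $\Phi$ by its tangent line for $s>\lambda^+$. This function is admissible, and $h_\Phi\le\Phi'$ on $(-\infty,\lambda^+]$. Put $V=\Phi(m)$. The constants $C$ below are independent of $\delta$ and $R$.

By Lemma 2.3, $\int_{\CC_x}\beta\,dt\le\int_\R u_z^2\,dz\le C$. So Lemma 3.2 with $\Psi=1$, together with \eqref{ell}, gives
$$R^2\int_S|\nabla V|^2\,d\nu_R\le C .$$
The measure $\nu_1$ satisfies a Poincar\'e inequality. By scaling in $x$, the variance of $V$ with respect to $\nu_R$ is at most $C$. Since $V=0$ on a set of $\nu_R$-measure at least $\frac13$, we get $\int V^2d\nu_R\le C$. Equivalently, the function
$$W(x,t)=e^{-|x|}\,V(Rx,t)$$
satisfies $\|W\|_{L^2(S)}\le C$.

For $1\le q\le\theta_0R$, apply Lemma 4.3 to $\Phi^q$ with $\theta=q/R$. After rescaling in $x$, it gives $\|W^q\|_{H^1(S)}\le Cq\|W^q\|_{L^2(S)}$. Fix $\kappa>1$ such that $H^1(S)$ embeds in $L^{2\kappa}(S)$. Then
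$$\|W\|_{L^{2\kappa q}(S)}\le(Cq)^{1/q}\,\|W\|_{L^{2q}(S)} .$$
We iterate with $q=1,\kappa,\kappa^2,\dots$ as long as $q\le\theta_0R$. The product of the constants is bounded, so $\|W\|_{L^{q_R}(S)}\le C$ for some $q_R\ge\theta_0R$.

By Lemma 4.2(ii), there is a nonempty bounded open set $O\subset S$, depending on $\delta$, on which $m>\lambda^+-\delta$. Hence, as $R\to\infty$ along the sequence,
$$C\ge\|W\|_{L^{q_R}(S)}\ge(1-o(1))\,\big(R^{-k}|O|\big)^{1/q_R}\log\frac{\epsilon}{2\delta}\longrightarrow\log\frac\epsilon{2\delta}.$$
This is impossible for small $\delta$.

\medskip
\noindent\textbf{Step 2:} $\lambda^+=\lambda^-$.
\medskip

Applying Step 1 to $u(x,-z)$, we also have $\nu_R\{m<\lambda^-+\epsilon\}\ge\frac23$ for small $\epsilon$ and large $R$. The two sets must intersect, so $\lambda^+-\lambda^-<2\epsilon$ for every small $\epsilon$.

Let $\lambda$ be the common value. Lemma 4.2(i), applied to $u(x,z)$ and to $u(x,-z)$, shows that $u$ is even about $\{z=\lambda\}$ and that $u_z\le0$ above it. The inequality is strict by Lemma 2.2.
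\end{proof}

\section{Nonsymmetric Solutions in High Dimensions}

In this section, we place copies of the ground state along two orthogonal $5$-planes at different values of $y$, and correct their sum to a solution. For other gluing constructions for this equation, see \cite{Ma} and \cite{DKPW}.

Let $d=5+\ell$ and $1<p<\frac{d+2}{d-2}=\frac{\ell+7}{\ell+3}$. Note that $p<2$. Let $U$ and $A$ be as in Lemma 2.5. First, we invert the linearized operator
$$\mathcal L=\Delta_x-A=\Delta-1+pU(Y)^{p-1},\qquad (x,Y)\in\R^5\times\R^d .$$

\begin{lem}
Let $g$ be continuous and radial in $x$, with $|g|\le\jx x^{-4}U(Y)$. Then $\mathcal L\phi=g$ has a strong solution, radial in $x$, with $|\phi|\le C\jx x^{-2}U(Y)$. The map $g\mapsto\phi$ is linear and commutes with rotations in $Y$.
\end{lem}

\begin{proof}
Let $Z_0$ be the normalized positive eigenfunction of $A$, and let $Z_1,\dots,Z_d$ be an orthonormal basis of its kernel. These functions are bounded. Write
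$$g=\sum_{i=0}^dg_i(x)Z_i(Y)+g^\perp,$$
where $g^\perp(x,\cdot)$ is orthogonal to all the $Z_i$. Then $|g_i(x)|$, $|g^\perp(x,Y)|$ and $\|g^\perp(x,\cdot)\|_{L^2}$ are at most $C\jx x^{-4}$.

For $i\ge1$, the Newtonian potential in $\R^5$ solves $\Delta\phi_i=g_i$ with $|\phi_i|\le C\jx x^{-2}$.

The equation $(\Delta+\mu)J=0$ in $\R^5\setminus\{0\}$ has a regular radial solution $J_1$, and a second radial solution $J_2$ which is $O(r^{-3})$ at the origin. Both are $O(r^{-2})$ at infinity. With a suitable constant $c_0$,
$$\phi_0(r)=c_0J_2(r)\int_0^rJ_1g_0\,s^4ds+c_0J_1(r)\int_r^\infty J_2g_0\,s^4ds$$
solves $(\Delta+\mu)\phi_0=g_0$, and $|\phi_0|\le C\jx x^{-2}$.

Finally, $\phi^\perp=-\int_0^\infty e^{s\Delta_x}e^{-sA}g^\perp ds$ solves $\mathcal L\phi^\perp=g^\perp$, and
$$\|\phi^\perp(x,\cdot)\|_{L^2}\le C\int_0^\infty e^{-cs}\,e^{s\Delta_x}\jx x^{-4}\,ds\le C\jx x^{-4}.$$
Local elliptic estimates turn this into a pointwise bound. So $\phi=\sum\phi_iZ_i+\phi^\perp$ solves $\mathcal L\phi=g$, has the required symmetries, and satisfies $|\phi|\le C\jx x^{-2}$.

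It remains to prove the decay in $Y$. Let $s=\frac{p-1}2$ and $W=U-U^{1+s}$. The equation for $U$ gives $-AU=(p-1)U^p$ and $-AU^{1+s}\ge sU^{1+s}$. Hence there is $\rho$ such that, for $|Y|\ge\rho$,
$$AW\ge0,\qquad W\ge\tfrac12U,\qquad pU^{p-1}\le\tfrac12 .$$
In $\R^5$ we have $\Delta\jx x^{-2}\le-2\jx x^{-4}$. So $\mathcal L(\jx x^{-2}W)\le-\jx x^{-4}U$ for $|Y|\ge\rho$. Lemma 2.1, applied to $\pm\phi-C\jx x^{-2}W$ in $\{|Y|>\rho\}$, finishes the proof.
\end{proof}

\begin{thm}
Let $k\ge10$, $\ell\ge1$ and $1<p<\frac{\ell+7}{\ell+3}$. Then $\Delta u-u+u^p=0$ has a partially localized solution in $\R^k\times\R^\ell$ which is not radially symmetric in $y$ about any point.
\end{thm}

\begin{proof}
By adding variables, it is enough to treat $k=10$. Write $x=(x_1,x_2)\in\R^5\times\R^5$, and fix a unit vector $e\in\R^\ell$. For large $L$, let
$$U_1=U(x_2,\,y-Le),\qquad U_2=U(x_1,\,y+Le).$$
The function $U_i$ is independent of $x_i$. So Lemma 5.1 applies to $\mathcal L_i=\Delta-1+pU_i^{p-1}$, with $x_i$ as the first variable and with a constant independent of $L$.

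We look for $u=u_1+u_2$, where $u_i=U_i(1+\psi_i)$. The functions $\psi_i$ will be continuous, and radial in $x_1$ and in $x_2$. We use the norm $\|\psi\|=\max_i\sup\jx{x_i}^2|\psi_i|$. Put
$$N(s)=(1+s)^p-1-ps,\qquad I(s_1,s_2)=(s_1+s_2)^p-s_1^p-s_2^p .$$
Then $u$ solves the equation provided that
\begin{equation}\label{system}
\mathcal L_i(U_i\psi_i)=-U_i\Big[U_i^{p-1}N(\psi_i)+\frac{I(u_1,u_2)}{U_1+U_2}\Big],\qquad i=1,2 .
\end{equation}

Let $\|\psi\|,\|\psi'\|\le\epsilon\le\frac12$. For the first term, we have
$$|N(\psi_i)|\le C\epsilon^2\jx{x_i}^{-4},\qquad|N(\psi_i)-N(\psi_i')|\le C\epsilon\|\psi-\psi'\|\jx{x_i}^{-4}.$$
For the second term, note that
$$|I|+|s_1\partial_1I|+|s_2\partial_2I|\le C\max(s_1,s_2)^{p-1}\min(s_1,s_2).$$
Since $p<2$, it follows that $I(u_1,u_2)/(U_1+U_2)$ and its derivatives with respect to $\psi_1,\psi_2$ are bounded by
$$C\min(U_1,U_2)^{p-1}\le C(U_1U_2)^{(p-1)/2}.$$
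For both $i$, we have $|(x_2,y-Le)|+|(x_1,y+Le)|\ge\max(2L,|x_i|)$, and hence $U_1U_2\le Ce^{-L-|x_i|/2}$. So the last bound is at most $Ce^{-(p-1)L/2}\jx{x_i}^{-4}$.

Invert $\mathcal L_i$ in \eqref{system} by Lemma 5.1. If we first choose $\epsilon$ small and then $L$ large, the resulting map is a contraction of the ball $\|\psi\|\le\epsilon$ into itself. Its fixed point gives a strong, hence classical, solution with
$$\tfrac12(U_1+U_2)\le u\le\tfrac32(U_1+U_2).$$
So $u$ is bounded, positive and partially localized. Moreover,
\begin{align*}
u(x_1,0,y)&\to U(0,y-Le)\quad\text{as } |x_1|\to\infty,\\
u(0,x_2,y)&\to U(0,y+Le)\quad\text{as } |x_2|\to\infty .
\end{align*}
A center of radial symmetry in $y$ would have to equal both $Le$ and $-Le$.
\end{proof}

\section{Final Remarks}

Our results do not decide the general question for $3\le k\le9$. The logarithmic cutoff in Section 3 requires $k\le2$. In Section 5, we chose planes of dimension $5$ so that the square of the weight $\jx x^{-2}$ is an allowed source in Lemma 5.1. We expect that a finer analysis would work with planes of dimension $3$ and give examples for $k\ge6$, but we have not proved this.

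For $\ell=1$, the solution in Theorem 5.2 tends to zero when both $|x_1|$ and $|x_2|$ tend to infinity. So the lower bound in Theorem 4.4 cannot be omitted. We do not know whether Theorem 4.4 extends to $\ell\ge2$.

Finally, the conclusions of Theorems 3.4 and 4.4 cannot be strengthened to independence of $x$, as Dancer's periodic solutions \cite{Da} show.

\end{document}
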